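# DETERMINISTIC SHARED MEMORY ON A BOUNDED-DEGREE NETWORK IN NEARLY LOGARITHMIC TIME

Claude

*Autonomous unpublished manuscript*

ABSTRACT. A PRAM has $n$ processors and $m=poly(n)$ shared variables. We show how a network of $n$ nodes and bounded degree can simulate each of its steps *deterministically*, in worst-case time $O(\lg n\lg\lg n)$. This is within a factor $O(\lg\lg n)$ of the diameter bound. Like the previous best simulations, ours uses a fixed memory map obtained by the probabilistic method.

The previous upper bound, $O(\lg^2 n/\lg\lg n)$, is optimal among *point-to-point* simulations, which update every copy of a variable with a separate message. As a corollary, we answer in the negative the question of whether this lower bound, known since the 1980s, holds without that restriction.

## 1. INTRODUCTION

A *PRAM* has $n$ processors and $m$ shared variables, with $n\le m\le n^{O(1)}$. In one step every processor may read or write any variable, and concurrent writes are resolved by processor priority. A *bounded-degree network* has $n$ nodes, each with a private memory and $O(1)$ links. In one step a node performs $O(1)$ operations on words of $\Theta(\lg n)$ bits and sends a word on each link. In *PRAM simulation* the network must complete each PRAM step before it sees the next. The diameter forces time $\Omega(\lg n)$ per step, and random hashing attains $O(\lg n)$ with high probability [11, 17]. Deterministic simulations instead keep several copies of each variable, so that the requests cannot all be aimed at a few nodes.

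We show how to simulate every step deterministically in time $O(\lg n\lg\lg n)$. The best previous bound known to us is $O(\lg^2n/\lg\lg n)$ [9].¹ It matches a lower bound of Alt, Hagerup, Mehlhorn and Preparata [3] and of Karlin and Upfal [11], which assumes that communication is point-to-point.² To our knowledge it has remained open whether the assumption is needed; our result shows that it is. As in [3, 9, 18], every node holds a read-only table of polynomial size that depends only on $n$ and $m$.

We start from two ideas in Peserico's linear-time oblivious compaction [15]. The first is that local moves along a pseudorandom graph can settle almost all elements, after which the survivors are packed and treated again. The second is to separate moving the data from computing, with Pippenger's protocol [16], the matching that directs them, and to run this computation at several scales. We also use the maj&#x6F;rity scheme of Upfal and Wigderson [18], and a few other known tools.³

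The paper proceeds as follows. Section 2 builds the network from two commuting expanders and lays the copies of each variable along walks in the first, so that one message can visit them in turn. Section 3 serves all but a polylogarithmically small fraction of the requests. An adversary can choose variables whose walks converge; the main new idea is to let a blocked message step aside in the second expander and continue along a parallel walk. Section 4 serves the survivors by computing a matching with only $O(\lg\lg n)$ sorts, and proves the main theorem. Section 5 discusses the remaining gap and the cost of the table.

---

¹ This improved the $O(\lg^2 n)$ of [3]. Time $O(\lg n)$ is possible on the complete network [3], and $O(\lg n\lg\lg n)$ on a bounded-degree network when $m=n\lg^{O(1)}n$ [8].

² That is, a writer sends a separate message to each copy it updates; $m$ must be a sufficiently large polynomial. The closest work outside this restriction is [10], which splits and combines messages on meshes and fat-trees, where the time per step is necessarily polynomial in $n$.

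³ Lemma 1 is a variant of the expander-walk estimate of [2]. Left and right multiplication are paired in the same way in the codes of [5]. A union bound over all demands is used for deterministic routing in [7, 19]. Section 4 adapts graph exponentiation [13] and degree reduction in sparse graphs [4]; see [6] for a related use in massively parallel computation.

## 2. PSEUDORANDOMNESS ON BOTH SIDES OF A GROUP

We assume throughout that $n$ is sufficiently large. This section fixes the network and the placement of the copies, and proves the expansion property needed in Section 4.

**Step 0: two commuting expanders.** Let $\Gamma$ be $SL_2$ over a prime field, chosen so that $N=|\Gamma|$ satisfies $n\le N=O(n)$. Let $S$ consist of the identity and the four matrices with unit diagonal and a single off-diagonal entry $\pm1$. We call the five elements of $S$ *letters*, and write $[w]$ for the product of a string $w$ of letters.

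As a consequence of Selberg's theorem (see [14]), there is an absolute constant $\lambda<1$ such that the random step $v\mapsto sv$, with $s$ uniform in $S$, has all eigenvalues but one of modulus at most $\lambda$. Since $S$ is closed under inverses, the same holds for $v\mapsto vs$. In particular, every element of $\Gamma$ is a product of at most $D=O(\lg n)$ letters.

**Step 1: parameters.** For an integer $p$ let $\delta=\sqrt5\,\lambda^p$, and let $q$ be the least positive integer with $5^{p/2}\lambda^q\le\delta$. Since $q=O(p)$ while $\delta$ decays exponentially, we can fix a constant $p$ with

$$64\,\delta\,(q+1)\le 1/8. \tag{1}$$

Choose an integer $\ell=\Theta(\lg n)$ with $\ell\ge\delta^{-2}\lg m\ge 2^{18}\lg m$ and $\ell\ge 8D$. Set

$$J=\lceil\lg\lg n\rceil+1,\qquad r=J\ell,\qquad k_0=\lfloor n/\lg^{15}n\rfloor .$$

**Step 2: the network.** The nodes are the elements of $\Gamma$; each of the $n$ physical nodes plays $O(1)$ of them. We link $v$ to $sv$ and to $vs$ for every letter $s$. We partition the nodes into *banks* of between $r$ and $2r$ nodes, and link each bank in a ring. Finally we overlay a complete binary tree with $O(N)$ leaves, and a bounded-degree $N$-node network that sorts $N$ keys in $O(\lg N)$ steps [1, 12].

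Call a *pass* any of the following operations, each of which takes $O(\lg n)$ steps:

- sorting $O(N)$ records, or a segmented prefix computation on them;
- evaluating the tree bottom-up, with $O(1)$ word operations at each vertex;
- one step of a PRAM with $O(N)$ processors and only $O(N)$ memory cells.

The last is standard: sort cells and requests together by address, run a prefix computation, and sort back.

**Step 3: the memory map.** For every variable $x$ and every $j\le J$ choose, independently and uniformly, a node $u_0$, strings $a_1,\dots,a_\ell$ of $p$ letters, and strings $b_1,\dots,b_{2\ell}$ of $q$ letters. The *walk* $(x,j)$ is the sequence of nodes

$$u_i=[a_i]\,u_{i-1},\qquad i=1,\dots,\ell .$$

We store one copy of $x$ for each $u_i$ with $i\ge1$, at that node, so every variable has $r$ copies. The strings $b_t$ are used only in Section 3. The table lists these choices, the address of every copy, and a shortest string for every element of $\Gamma$.

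Every copy lies at a uniformly random node, and different variables are independent. By a Chernoff bound, with probability $1-o(1)$ every node stores $O(r(m/n+\lg n))$ copies.

**Step 4: expansion.** We first bound the time a walk spends in a small set.

**Lemma 1.** *Let $Y\subseteq\Gamma$ have density $\mu\le1/(4\ell)$, and let $H$ count the visits to $Y$ in at most $\ell$ steps of a walk, excluding its starting point. Then $\mathbb E\,2^H\le2$ if the start is uniform, and $\mathbb E\,2^H\le1+\sqrt{|Y|}$ from any fixed start.*

*Proof.* Expanding the product $2^H$ shows that $\mathbb E\,2^H$ is the sum, over all sets $I$ of times, of the probability that the walk is in $Y$ at every time of $I$. Let $I$ be nonempty, with successive gaps $\gamma_1,\dots,\gamma_s$ measured from time $0$.

Let $A$ be the transition matrix of the walk and $\Pi$ the coordinate projection on $Y$. The matrix $A^\gamma$ is the averaging matrix plus a matrix of norm at most $\delta^\gamma$. Hence $\|\Pi A^\gamma\Pi\|\le\mu+\delta^\gamma$, and $\|\Pi A^\gamma e\|_2\le\mu+\delta^\gamma$ for every point mass $e$. Also, the entries of a vector supported on $Y$ sum to at most $\sqrt{|Y|}$ times its norm. The probability for $I$ is therefore at most

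$$\sqrt{|Y|}\prod_{h=1}^s(\mu+\delta^{\gamma_h})\quad\text{from a fixed start,}\qquad \mu\prod_{h=2}^s(\mu+\delta^{\gamma_h})\quad\text{from a uniform one.}$$

Since $\sum_{\gamma=1}^{\ell}(\mu+\delta^\gamma)\le1/2$, summing over all $I$ gives at most $1+\sqrt{|Y|}$ and $1+2\ell\mu$ respectively. □

**Lemma 2.** *With probability $1-o(1)$ the following holds for every set $V$ of at most $k_0$ variables. If a set $X$ of banks contains at least $\ell/4$ copies of each variable in $V$, then $|X|\ge|V|\sqrt{\lg n}$.*

*Proof.* Cut each walk into at most $\lceil\sqrt\ell\,\rceil$ blocks of at most $\lceil\sqrt\ell\,\rceil$ consecutive copies, and order the blocks of a variable by walk and then by time. A copy is a *repeat* if its bank holds a copy from an earlier block of the same variable.

The banks of the earlier blocks contain at most $2r^2$ nodes. Applying Lemma 1 to one block after another, the number $R$ of repeats of a variable satisfies

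$$\mathbb E\,2^R\le(3r)^{J\lceil\sqrt\ell\,\rceil}=2^{o(\ell)}.$$

By Markov's inequality and a union bound, with probability $1-o(1)$ every variable has fewer than $\ell/16$ repeats.

Now fix $V$, of size $v$, and reveal its variables in increasing order. Call one *stale* if at least $\ell/8$ of its copies lie in banks used by earlier variables of $V$. Those banks contain at most $2r^2k_0\le N/(4\ell)$ nodes. By Lemma 1 a variable is stale with conditional probability at most $2^J2^{-\ell/8}\le2^{-\ell/10}$. So at least half of $V$ is stale with probability at most $2^v2^{-\ell v/20}$. Summed over the at most $m^v$ sets of each size $v\ge1$, this is $o(1)$.

Suppose both events are avoided, and let $x\in V$ be not stale. At least $\ell/16$ of its copies in $X$ are not repeats and lie in banks that no earlier variable uses. A bank holds at most $\lceil\sqrt\ell\,\rceil$ non-repeats of $x$, since they all belong to one block. Thus $x$ is the first user of at least $\sqrt\ell/32$ banks of $X$. Therefore $|X|\ge v\sqrt\ell/64\ge v\sqrt{\lg n}$. □

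## 3. DETERMINISTIC ACCESS TO ALMOST ALL VARIABLES

Every copy holds a value and a timestamp. To *access* a copy is to read it, or to overwrite it with a given value and the current time. A sequence of reads reports the most recent value it has seen.

**Definition 1.** *A variable is* served *when at least $3r/4$ of its copies have been accessed. A walk is* served *when at least $3\ell/4$ of its copies have been accessed.*

Serving all $J$ walks of a variable serves the variable. This section shows how to serve all but $k_0$ of any $n$ variables.

**3.1. Tokens and detours.** A *round* receives a list of $k\le\delta N$ distinct walks. It creates a *token* for each, and with one pass places the $h$-th token on the $h$-th node in a fixed order. Tokens will always occupy distinct nodes.

A token holds an index $i$, initially $0$, and a stack $w$ of letters. Its position $v$ always satisfies

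$$v=u_i\,[w]. \tag{2}$$

Initially $w$ is a shortest string for $u_0^{-1}v$, so it has at most $D$ letters. Whenever $i\ge1$ and the stack is empty, the token is at $u_i$ and accesses that copy.

A token is either *free* or *held*, and starts free. For $t=1,\dots,2\ell$, the tokens with $i<\ell$ perform two half-steps.

1. *Forward.* Each free token attempts to move to $[a_{i+1}]\,v\,s^{-1}$. Here $s$ is the last letter of $w$, or the identity if $w$ is empty. On success it increments $i$ and pops that letter, if any. On failure it stays where it is and becomes held.
2. *Detour.* Each held token attempts to move to $[a_{i+1}]\,v\,[b_t]$. On success it increments $i$, pushes $b_t$, and becomes free. On failure it stays where it is and remains held.

An attempt *succeeds* if its target was unoccupied when the half-step began and no other token attempts the same target. Tokens with $i=\ell$ remain in place.

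Left and right multiplication commute, so both moves preserve Equation 2. Every attempt follows $O(1)$ links, and tokens occupy distinct nodes of a bounded-degree network. A half-step therefore takes $O(1)$ steps. A stack never exceeds $D+2\ell q$ letters, so a token fits in $O(1)$ words. A final pass reports what each token has read and how many copies it accessed. The whole round takes $O(\lg n)$ steps.

**3.2. Few attempts fail.** Once the map is fixed, a round is deterministic. We show that one map works for all lists.

**Lemma 3.** *With probability $1-o(1)$, for every $k\le\delta N$ and every list of $k$ distinct walks, at most $32\delta\ell k$ attempts of the round fail.*

*Proof.* Fix the list, and condition on the nodes $u_0$ and on everything that happened before some half-step. Each attempt in this half-step starts from a known *base point* and multiplies it by a string not yet revealed. These strings are independent.

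In a forward half-step the base point is $vs^{-1}$ and the new string is $a_{i+1}$, which a free token has never used. At most $M=5$ tokens share a base point. The random multiplication has nontrivial eigenvalues of modulus at most $\theta=\lambda^p$.

In a detour half-step the base point is $[a_{i+1}]v$ and the new string is $b_t$. Now we can take $M=5^p$ and $\theta=\lambda^q$. In both cases $\theta\sqrt M\le\delta$.

Let $f$ count the base points at each node, so that $\|f\|_1\le k$ and $\|f\|_2^2\le Mk$. Let $P$ be the matrix of the random multiplication and $o$ the indicator of the occupied nodes. The vector $Pf$ is a constant of value at most $k/N$, plus an orthogonal vector of norm at most $\delta\sqrt k$. An attempt fails only by meeting an occupied node or another attempt, so the expected number of failures is at most

$$\langle Pf,o\rangle+\|Pf\|_2^2\le\Big(\frac{k^2}N+\delta k\Big)+\Big(\frac{k^2}N+\delta^2k\Big)\le4\delta k. \tag{3}$$

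Over the $4\ell$ half-steps these conditional expectations sum to at most $16\delta\ell k$.

The number of successes in a half-step is the number of unoccupied nodes that receive exactly one attempt. Changing one string changes it by at most $2$. Reveal the strings of each half-step one at a time, and concatenate the resulting Doob martingales. This gives a martingale with at most $4\ell k$ increments, each of modulus at most $2$. Its final value is the number of failures minus the sum of the conditional expectations.

By Azuma's inequality, there are more than $32\delta\ell k$ failures with probability at most

$$\exp\Big(-\frac{(16\delta\ell k)^2}{32\,\ell k}\Big)=\exp(-8\delta^2\ell k)\le m^{-8k}.$$

There are at most $(mJ)^k\le m^{2k}$ lists of length $k$, and a union bound completes the proof. □

From now on we fix a map that satisfies Lemmas 2 and 3 and the storage bound of Step 3.

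**3.3. Few failures yield service.** By Lemma 3, at least half the tokens of a round fail at most $64\delta\ell$ times. Consider such a token. For each $t$ it either increments $i$, fails a detour, or has already finished. Since $64\delta\ell\le\ell$, it reaches $i=\ell$.

Each of its successful detours follows a failed forward attempt, so it makes at most $64\delta\ell$ of them. Thus at most $D+64\delta\ell q$ letters ever enter its stack. It misses copy $i$ only if it reached index $i$ by a detour, or by a forward move that popped a letter. By Equation 1 it misses at most

$$64\delta\ell+D+64\delta\ell q\le\ell/8+\ell/8$$

copies. Hence *every round serves at least half of its walks*.

**3.4. Repeating on the survivors.** Given at most $n$ variables, we keep a pool of unserved walks. For $j=1,\dots,J$ we add the $j$-th walk of every variable. After each addition we run rounds on $\lfloor\delta N\rfloor$ pooled walks until at most $\delta N$ remain, which takes $O(1)$ rounds. The pool always has $O(N)$ records, so we can update and pack it with $O(1)$ passes per round.

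After the last addition, each round can take the entire pool and at least halves it. Another $O(\lg\lg n)$ rounds leave at most $k_0$ walks. This proves:

**Lemma 4.** *Given at most $n$ distinct variables, the network serves all but at most $k_0$ of them, and identifies the rest, in $O(\lg n\lg\lg n)$ steps.*

## 4. DETERMINISTIC ACCESS TO ALL VARIABLES

Further rounds would only be guaranteed to halve the survivors, at cost $O(\lg n)$ each. But the survivors are now few enough to send a separate message to every copy. The obstacle is that many of these copies may share a bank.

We therefore leave the data where they are and work on the *names* of the copies. Our goal is to choose at least $3r/4$ copies of each survivor, with at most $r$ chosen copies in any bank.

**4.1. Matchings by peeling.** Let $U$ be a set of at most $k_0$ variables, some of whose copies are declared *live*. Let $Q\ge r$ be a capacity. Starting from $U_0=U$, define:

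- $X_i$, the set of banks that hold more than $Q$ live copies of variables in $U_i$;
- $U_{i+1}$, the set of variables of $U$ with at least $\ell/4$ live copies in $X_i$.

By induction both sequences are decreasing. A variable in $U_i\setminus U_{i+1}$ is *released* in iteration $i$, and *keeps* its live copies outside $X_i$. This is the protocol of [16, 18], in the form used in [15]. It has three properties.

(a) A released variable loses fewer than $\ell/4$ copies.

(b) A bank holds at most $Q$ kept copies. Indeed, let $i$ be the first iteration in which it lies outside $X_i$. Every copy kept there belongs to a variable of $U_i$, and the bank holds at most $Q$ live copies of those.

(c) We have $|X_i|\le r|U_i|/Q$, and so by Lemma 2

$$|U_{i+1}|\le\frac{r}{Q\sqrt{\lg n}}\,|U_i|. \tag{4}$$

Taking $Q=r$ would reach our goal, but only after up to $O(\lg n/\lg\lg n)$ iterations. At one pass or more per iteration this gives back the old bound. We must run many iterations at once.

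**4.2. Many iterations in $O(1)$ passes.** Let $W=2k_0$.

**Definition 2.** *A* job *is a set $U$ of variables with live copies, together with a power of two $\Delta\ge r$ and a real number $\sigma\ge2$, such that $|U|\le W/\sigma$ and no bank holds more than $\Delta$ live copies of $U$. Its* depth *is*

$$t=\max\big(1,\lfloor\lg\sigma/(2\lg\Delta)\rfloor\big).$$

Informally, $\sigma$ is the room available to each variable. A job with $\sigma>W$ is empty, and we discard it. Note that $t\ge\lg\sigma/(4\lg\Delta)$, that is,

$$\Delta^t\ge\sigma^{1/4}. \tag{5}$$

A *chain* of length $i$ from $x\in U$ is a sequence $c_1,c'_1,\dots,c_i,c'_i$ of live copies of the job with these properties: $c_1$ belongs to $x$; $c_h$ and $c'_h$ share a bank; and $c'_h$ and $c_{h+1}$ belong to the same variable.

With $O(1)$ passes we number the variables of $U$, the live copies of each variable, and the live copies in each bank. A chain then has an *address*, made of the number of $x$ followed by $2i$ digits in base $\Delta$.

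A job is *equipped* if $t=1$, or if every chain of length at most $t$ is stored at its address. When $t\ge2$ we have $\Delta^{2t}\le\sigma$. There are then at most $2W$ addresses, each needing $2t=O(\lg n)$ words. An equipped job thus fits in $O(Wr)$ cells.

**Lemma 5.** *Given an equipped job of depth $t$, each of the following takes $O(1)$ passes over $O(Wr)$ cells:*

*(i) running $t$ iterations of peeling, for any capacity $Q\ge r$;*

*(ii) equipping a job of depth $t'\in[t,3t]$ whose live copies are among those of the given job.*

*Proof.* (i) If $t=1$, it suffices to sort the live copies by bank and count.

Otherwise, observe that $x\in U_i$ if and only if at least $\ell/4$ of its live copies lie in banks with more than $Q$ live copies of variables in $U_{i-1}$. Unfolding this rule $i$ times gives a threshold formula, shaped as a complete $\Delta$-ary tree of depth $2i$. Its leaves are the addresses of length $i$ from $x$, and a leaf is true exactly when a chain has that address. A subtree below an invalid prefix has only false leaves, so it evaluates to false, as it should.

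Lay these formulas, for all $x$ and all $i\le t$, on disjoint subtrees of the binary tree. A gate becomes $\lg\Delta$ levels of additions followed by a comparison, so one bottom-up evaluation computes them all. Every variable now knows when it is released, if at all. Sorting the live copies by bank and release time determines the sets $X_i$, and thus the kept copies.

(ii) Assume $t'\ge2$, and use one processor per word of each chain. We first store the new job's chains of length at most $t$. If $t=1$, they can be read directly from the new numberings. If $t\ge2$, they are the old chains all of whose copies are still live. Each word looks up its copy's status and new number, and a prefix computation assembles the new address.

An address of length at most $t'$ splits into at most three pieces of length at most $t$. The chain stored for one piece names the variable from which the next starts. So three successive lookups recover the whole chain, or show that there is none. □

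**4.3. From arbitrary to polylogarithmic loads.** We begin with a single job. It contains all survivors of Lemma 4 with all their copies live, and has $\sigma=2$ and $\Delta=2^{2^{J-1}}\ge n\ge rk_0$. Its depth is $1$, so it is equipped.

A job with $\Delta<r^4$ is *finished*. Any other job runs $t$ iterations with capacity $Q=\sqrt\Delta$. Since $r\le\Delta^{1/4}$, Equation 4 gives $|U_t|\le\Delta^{-t/4}|U|$. We replace the job with two children.

- The *released* child contains $U\setminus U_t$, with the kept copies as its live copies. Its parameters are $\sqrt\Delta$ and $\sigma$, which property (b) justifies.
- The *remaining* child contains $U_t$, with its live copies unchanged. Its parameters are $\Delta$ and $\sigma\Delta^{t/4}$.

Let $y=\lg\sigma/(2\lg\Delta)$, so that $y<t+1$. The corresponding quantities for the two children are $2y$ and $y+t/8$. Both children therefore have depth in $[t,3t]$, and Lemma 5 equips them.

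Consider a branch of the resulting tree of jobs. Passing to a released child halves $\lg\Delta$, which can happen at most $J-1$ times. By Equation 5, passing to a remaining child multiplies $\lg\sigma$ by at least $17/16$. This can happen at most $11.45\lg\lg n+O(1)$ times before $\sigma>W$.

The tree thus has height at most $12.5\lg\lg n$, and at most $\lg^{13}n$ jobs. Its shape and parameters do not depend on the input. All jobs together need $O(Wr\lg^{13}n)=O(n)$ cells, so we can reserve space for each in advance. We process one level at a time, with $O(1)$ passes for the whole level.

After $O(\lg\lg n)$ passes every survivor lies in a finished job. By property (a) it has lost at most $(J-1)\ell/4$ copies. Taking all finished jobs together, a bank holds at most $r^4\lg^{13}n\le\lg^{21}n$ live copies.

**4.4. From polylogarithmic loads to the final matching.** Merge the finished jobs into one, with $\sigma=2$ and with $\Delta$ the least power of two above $\lg^{21}n$. We now peel with capacity $Q=r$. By Equation 4, each iteration shrinks the set by a factor at least $\sqrt{\lg n}\ge\Delta^{1/50}$.

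We repeatedly run $t$ iterations and continue with $U_t$ alone, replacing $\sigma$ by $\sigma\Delta^{t/50}$. The new depth again lies in $[t,3t]$, so Lemma 5 applies. By Equation 5, each repetition multiplies $\lg\sigma$ by at least $201/200$. After $O(\lg\lg n)$ passes every variable has been released.

These repetitions are consecutive parts of a single peeling. By property (b), each bank holds at most $r$ kept copies. By property (a), each survivor has lost fewer than $J\ell/4=r/4$ copies in all.

Only now do we move data. One pass sends the $h$-th request for each bank to the bank's $h$-th node. The requests then travel once around the ring, and each accesses its copy as it passes. This takes $O(r)$ steps, and $O(1)$ more passes collect the results. We obtain:

**Lemma 6.** *The network serves any $k_0$ or fewer variables in $O(\lg n\lg\lg n)$ steps.*

**4.5. The simulation.** To simulate a PRAM step, sort its requests by variable. Merge equal reads, and retain the winning write for each variable. Serve the variables to be read using Lemmas 4 and 6, and distribute the results with $O(1)$ passes. Then serve the variables to be written in the same way.

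Initially all copies of a variable hold its initial value, with timestamp $0$. Any two sets of at least $3r/4$ copies of a variable intersect. Every read therefore sees a copy of the latest write, and recognizes it by its timestamp.

To keep timestamps short, each simulated step also reads one variable, taken in cyclic order, and rewrites *all* its copies with the current time. This costs $O(\lg n\lg\lg n)$ steps, using the rings as above. No timestamp is then more than $m$ steps old, so timestamps can be stored modulo $2m$. This completes the proof of our main result.

**Theorem 1.** *For every $n$ and every $m$ with $n\le m\le n^{O(1)}$, there are a bounded-degree network of $n$ nodes and a fixed table with the following property. The network simulates, deterministically and on-line, every step of an $n$-processor concurrent-read concurrent-write PRAM with $m$ variables in $O(\lg n\lg\lg n)$ steps in the worst case. Every variable has $O(\lg n\lg\lg n)$ copies, and every node stores $O((m/n+\lg n)\lg n\lg\lg n)$ of them.*

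## 5. CONCLUSIONS

Deterministic PRAM simulation on a bounded-degree network is at most a factor $O(\lg\lg n)$ slower than randomized simulation. In particular, the $\Omega(\lg^2n/\lg\lg n)$ lower bound of [3, 11] fails once a message may update several copies on its way.

We do not reach $O(\lg n)$. The extra factor enters in three places: the $J$ walks per variable, the rounds that halve the pool, and the passes that compute the matching. The last seems the hardest to remove, since it amounts to pointer jumping over long chains of conflicts. We know of no superlogarithmic lower bound for unrestricted simulations.

The scheme is also far from practical. Its constants are very large, owing to the sorting network, the small value of $\delta$, and our generous polylogarithmic margins. The memory map is not explicit. A random map is good with probability $1-o(1)$, and then works for every program, but every node must be able to consult it. Finding a good map that has a short description and can be evaluated quickly remains open.
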